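\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts}

\title{A connective image of $J$ spectrum at height two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\newcommand{\ra}{\rightarrow}
\newcommand{\sm}{\wedge}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
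\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\String}{\mathrm{String}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Scyc}{S^{\mathrm{cyc}}}
\newcommand{\dfn}{\textbf}

\begin{document}

\begin{abstract}
We construct a connective $E_\infty$-ring whose $K(1)$-localization is
the $K(1)$-local sphere and whose $K(2)$-localization is the cyclotomic
$\Z_p^\times$-extension of the $K(2)$-local sphere.  For $p\geq5$ it is
built from eight copies of $\tmf$, and there are resolutions of the
same shape with level structure at $2$ and $3$.  It follows that, at
every prime, the connective covers of the completed $E(2)$-local sphere
and of the $K(2)$-local sphere lie in the thick subcategory generated
by $\tmf_p$.  The proof rests on a freeness theorem for integral
quasimodular forms in two variables.
\end{abstract}

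\maketitle

\section{Introduction}

This paper describes the $K(2)$-local sphere by means of a finite
complex of holomorphic modular forms, whose shape does not depend on
the prime.  The model is the connective image of $J$ spectrum, the fiber
of a map $ko\ra\Sigma^4ksp$, whose $K(1)$-localization is the
$K(1)$-local sphere.  The search for a counterpart at height two led
Mahowald and Rezk \cite{MR} to the spectrum $Q(3)$, and Behrens
\cite{Beh06,Beh07} to the spectra $Q(\ell)$, which are made from
isogenies of elliptic curves.  According to Behrens' conjecture these
give half of the $K(2)$-local sphere or, at the prime $2$, half of a
quadratic extension $\tilde S$ of it.

We obtain the whole sphere by starting from the string orientation,
which gives a map of $E_\infty$-rings
$$T=\Sigma^\infty_+K(\Z,3)\ra M\String\ra \tmf.$$
Fix a prime $p$.  The cyclotomic $\Z_p^\times$-Galois extension $\Scyc$
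of $L_{K(2)}S^0$ is a factor of $L_{K(2)}T$.  Discarding the other
factor from $L_2T$ leaves an $E_\infty$-ring $J$ with
$$L_{K(1)}J\simeq L_{K(1)}S^0,\qquad L_{K(2)}J\simeq \Scyc.$$
Our main theorem \eqref{thm:resolution} is that at every prime there is
a resolution
$$J\sm F\ra R\ra \Sigma^4R\vee\Sigma^8R\vee\Sigma^{12}R\ra
\Sigma^{12}R\vee\Sigma^{16}R\vee\Sigma^{20}R\ra\Sigma^{24}R,$$
where $R=L_2\tmf\sm F$.  Here $F=S^0$ for $p\geq5$, while at $2$ and $3$
it is the finite complex with $\tmf\sm F\simeq\tmf_1(3)$, respectively
$\tmf_1(2)$.  This has the following consequences.
\begin{enumerate}
\item For $p\geq5$ the connective cover $j$ of $J$ is built from eight
  copies of connective $\tmf$, in dimensions $0,3,7,10,11,14,18,21$
  \eqref{cor:eight}.  The $K(2)$-local sphere is the localization of an
  $E_\infty$-ring built from sixteen copies \eqref{cor:sphere}.
\item At every prime, including $2$, the connective covers of
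  $(L_2S^0)^\wedge_p$ and $L_{K(2)}S^0$ lie in the thick subcategory of
  spectra generated by $\tmf^\wedge_p$ \eqref{thm:thick}.
\end{enumerate}

Behind this is a theorem about modular forms.  For $p\geq5$, let
$\Gamma$ be the ring of rational polynomials in $c_4,c_6,c_4',c_6'$ and
$E_2'-E_2$ which are $p$-integral on every Hecke correspondence
$X_0(c^2)$ with $c$ prime to $6p$.  There is a similar ring with level
structure at $2$ and $3$.  We show that $\Gamma$ is a \emph{free} module
over the ring of holomorphic modular forms \eqref{thm:free}.  It is a
connected Hopf algebroid of finite type, and for $p\geq5$ its cohomology
is the associated graded of $\pi_*j$.  The proof compares two counts.
The rank of $\Gamma$ is known.  The number of analogous functions in
characteristic $p$ is bounded above using Hecke curves and the group
algebra of the norm one stabilizer group, and the two counts agree.  We
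do not give closed formulas for the maps in the resolution, and we do
not address Behrens' conjecture itself.

Several of the ingredients have appeared in other settings.  Finite
$K(2)$-local resolutions by fixed points of Morava $E$-theory are
constructed in \cite{GHMR,Henn,BG,BBH}.  These are completed at the
supersingular locus, whereas ours is defined over the whole compactified
modular curve.  The relation between $K(\Z,3)$ and $\Scyc$ is due to
Westerland \cite{Wes}; see also \cite{CSY}.  Davies \cite{Dav} studies a
different height two image of $J$ spectrum, the fiber of an Adams
operation minus the identity on $\tmf$.  Modular forms in two variables,
without $E_2$, describe cooperations in elliptic cohomology
\cite{Bak,Lau,BOSS}.  The use of Hecke curves to test such forms, and to
study the $\beta$-family, comes from \cite{BOSS,Beh09}, and our
treatment of group algebras follows Lazard \cite{Laz}.

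Statement (2) is the conclusion of the Hahn--Wilson conjecture for the
local spheres, with $\tmf$ as the generator.  Lee and Pstr\k{a}gowski
\cite{LP} prove that conjecture at height one, and prove its
$K(n)$-local analogue.  Counterexamples at height two are announced in
\cite{OAI2}, so (2) should not be expected to follow formally from the
finite generation of $\pi_*L_{K(n)}S^0$ announced in \cite{OAI1}.  We
use none of these three papers.

\section{Topological modular forms over $K(\Z,3)$}
\label{sec:setup}

All spectra are $p$-local, and $\kk=\overline{\F}_p$.  An element of
degree $2n$ is said to have \dfn{weight} $n$.  We use an $E_\infty$
$\tmf$-algebra $r$, with $A=\pi_*r$, and a finite complex $F$ such that
$r\simeq\tmf\sm F$ as $\tmf$-modules \cite{HiL,Mat}.
$$
\begin{array}{c|c|c|c|c|c}
p & r & A & v & b & \text{cells of $F$}\\ \hline
2 & \tmf_1(3) & \Z_{(2)}[a_1,a_3] & a_1 & a_3 & 0,2,4,6,6,8,10,12\\
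3 & \tmf_1(2) & \Z_{(3)}[a_2,a_4] & a_2 & a_4 & 0,4,8\\
\geq5 & \tmf & \Z_{(p)}[c_4,c_6] & E_{p-1} & E_{p+1} & 0
\end{array}
$$
The elements $v$ and $b$ have weights $p-1$ and $p+1$.  Modulo $p$, the
form $v$ is the Hasse invariant.  It has simple zeros, and $b$ does not
vanish at any of them \cite{KM,Ser}.  So $p,v,b$ is a regular sequence
whose radical is the homogeneous maximal ideal $\fm$.  Put
$B=A/(p,v,b)$.  This is $\F_p$ for $p\leq3$, and has top weight $2p-10$
for $p\geq5$.

Put $R=L_2r$.  For an $r$-module $M$, the fiber of $M\ra L_2M$ is the
local cohomology of $M$ at $\fm$, the fiber of $L_2M\ra L_1M$ is
$\Sigma^{-2}M[1/b]/(p^\infty,v^\infty)$, and
$L_{K(1)}M=M[1/v]^\wedge_p$.  The endomorphism ring of a height two
formal group over $\kk$ is
$$\OO_D=W(\F_{p^2})\langle\Pi\rangle/(\Pi^2=p,\ \Pi a=\bar a\Pi).$$

The fibration $K(\Z,3)\ra B\String\ra B\Spin$ gives an $E_\infty$ map
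$T\ra M\String$ with $M\String\sm_TS^0=M\Spin$.  The string orientation
\cite{AHR} then makes $r$ a commutative $T$-algebra.  We need three
known facts.
\begin{enumerate}
\item[(a)] Rationally $T$ is the free commutative algebra on a class of
  degree $3$.  The unit $S^0\ra T$ is a $K(1)$-equivalence \cite{RW}.
\item[(b)] If $k$ is a Morava $K$-theory of height two, then $k_*T$ is
  even and ind-\'etale over $k_*$, and it classifies Weil pairings on
  the formal group \cite{RW,AS,HoL}.  Over $\kk$ these pairings form a
  free $\Z_p$-module of rank one, on which $\OO_D^\times$ acts through
  the reduced norm.
\item[(c)] The map $K(\Z,3)\ra BU\langle6\rangle$ sends a cubical
  structure to the Weil pairing of its biextension \cite{AS}.
\end{enumerate}
The map $T\ra M\String$ factors through $MU\langle6\rangle$, where the
string orientation is given by the theorem of the cube \cite{AHS,AHR}.
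The associated biextension is, up to sign, the Poincar\'e biextension.
Hence $T\ra r$ classifies, up to sign, the classical Weil pairing of a
supersingular curve.  This is a generator of the module in (b), and an
isogeny multiplies it by the degree.

The generators form an open and closed subscheme of $\Spec k_*T$,
invariant under the extended stabilizer group.  By descent from Morava
$E$-theory this determines an idempotent $\varepsilon$ in
$\pi_0L_{K(2)}T$.  Let $\Scyc$ be the corresponding factor.  If $k$ is
two-periodic with $k_0=\kk$, then $k_0\Scyc$ is the ring of locally
constant functions $\Z_p^\times\ra\kk$.  We define $E_\infty$-rings
$$J=L_1T\times_{L_1\Scyc}\Scyc,\qquad j=\tau_{\geq0}J.$$
Thus $L_1J=L_1T$ and $L_{K(2)}J=\Scyc$.  Call a $T$-module
\dfn{admissible} if it is $E(2)$-local and $\varepsilon$ acts as the
identity on its $K(2)$-homology.  Both $J$ and $R$ are admissible, and
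admissible modules are closed under cofibers.

\begin{lemma}\label{lem:admissible}
We have $r\sm_TJ\simeq R$.  If $M$ is admissible and $r\sm_TM=0$, then
$M=0$.
\end{lemma}
\begin{proof}
By (b) every graded $k_*T$-module is flat, so
$k_*(r\sm_TM)=k_*r\otimes_{k_*T}k_*M$.  The map $L_2T\ra J$ is an
$L_1$-equivalence, and on $k$-homology it inverts $\varepsilon$, which
maps to $1$ in $k_*r$.  This proves the first claim.

The reduced norm $\OO_D^\times\ra\Z_p^\times$ is onto, so $k_*r$ is
faithfully flat over $k_*J$.  Hence $k_*M=0$.  By (a), $r\sm M$ is
$K(1)$-acyclic, and therefore so is $M$.  Finally $H\Q\sm_TM=0$, since
$H\Q$ is an $r$-algebra.  As $T_\Q$ is an extension of $H\Q$ by
$\Sigma^3H\Q$, we get $M_\Q=0$.
\end{proof}

Let $I=A\otimes_{MU_*}MU_*MU\otimes_{MU_*}A$.  It classifies strict
isomorphisms $\hat C\ra\hat C'$ between the formal groups of two curves,
each equipped with a differential and a level structure.  For $f\in A$
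we write $f$ and $f'$ for its two images in $I$, and $df=f'-f$.  We
write $t_1\in I$ for the coefficient of $z^p$ in the universal
isomorphism.

Fix a level structure on the Tate curve over $W(\kk)[[q]]$.  The
isomorphisms between the formal groups of two Tate curves are indexed
by $\lambda\in\Z_p^\times$.  So a homogeneous element $f$ of
$I[1/v]^\wedge_p$ has a \dfn{$q$-expansion}
$$f(q,q',\lambda)\in W(\kk)[[q,q']],$$
which is locally constant in $\lambda$ modulo each power of $p$.  If
$f\in A$ has weight $n$, the expansions of $f$ and $f'$ are $f(q)$ and
$\lambda^nf(q')$.  Modulo $p$, the elements of $I[1/v]$ are sections of
line bundles on a $\Z_p^\times$-torsor over the product of two copies of
the ordinary modular curve.  That product is smooth and geometrically
connected, so $q$-expansion is injective modulo $p$ in each weight.  By
Igusa's theorem \cite[Chapter 12]{KM} the torsor itself is geometrically
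connected.

\begin{prop}\label{prop:local}
Let $N=r\sm_Tr$.
\begin{enumerate}
\item $\pi_*N_\Q=(A\otimes A)_\Q[g]$, with $g$ of weight $2$.
\item $\pi_*L_{K(1)}N=I[1/v]^\wedge_p$, and $g$ can be chosen so that
$$g(q,q',\lambda)=\tfrac1{24}\bigl(\lambda^2E_2(q')-E_2(q)\bigr).$$
\item $\pi_*\bigl(N[1/b]/(p,v)\bigr)=\OO(\cS)$, where
  $\cS\subset\Spec I[1/b]/(p,v)$ is the closed subgroupoid of
  isomorphisms which preserve the Weil pairing.  The scheme $\cS$ is
  pro-finite \'etale over $\Spec A[1/b]/(p,v)$.
\end{enumerate}
\end{prop}
\begin{proof}
The rational generator of $\pi_3T$ has a unique nullhomotopy in
$M\String_\Q$.  Let $g\in\pi_4(M\String\sm_TM\String)_\Q$ be the
difference of the left and right nullhomotopies.  Then (1) follows from
(a).  So does the first part of (2), because $r[1/v]$ is Landweber
exact.

The map $M\String\sm_TM\String\ra M\Spin\sm M\Spin$ is a
$K(1)$-equivalence.  It sends $g$ to $\xi'-\xi$, where $\xi$ is the
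difference between the nullhomotopies in $M\String_\Q$ and in $S^0_\Q$.
Since $M\Spin=M\String\sm_TS^0$, the class $\xi$ generates
$\pi_4M\Spin_\Q$.  The $q$-expansion of
$M\Spin\ra L_{K(1)}M\String\ra L_{K(1)}r$ is the Witten genus, because
this is true of its restriction to $M\String$.  The Witten genus of a
spin $4$-manifold is $\hat A\cdot E_2$.  Rescaling $g$ gives (2).

For (3), the spectrum $k=r[1/b]/(p,v)$ is a finite product of Morava
$K$-theories.  The ring $k_*r=I[1/b]/(p,v)$ is a union of finite \'etale
$k_*$-algebras \cite[\S6.1]{Rav86}.  By flatness,
$\pi_*(k\sm_Tr)=k_*\otimes_{k_*T}k_*r$.  The two maps out of $k_*T$
classify the Weil pairing of $C$ and the pullback of that of $C'$.
\end{proof}

\section{Quasimodular forms in two variables}

Let $\Gamma\subset(A\otimes A)_\Q[g]$ be the graded subring of elements
whose $q$-expansion is integral for all $\lambda\in\Z_p^\times$.  It
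contains $A\otimes A$ and $g$.  Quasimodular forms of a given weight are
determined by their $q$-expansions, and the variable $\lambda$ separates
the weights in the second variable.  So $q$-expansion is injective in
each weight, also over $\Q_p$, and $\Gamma_n$ is a finitely generated
lattice of full rank.  By \eqref{prop:local} and the arithmetic square,
$$\Gamma=\pi_{2*}L_1N.$$

\begin{thm}\label{thm:free}
The ring $\Gamma$ is a free $A$-module.  Any homogeneous basis, with
weights $d_i$, lifts to an equivalence of $r$-modules
$\bigvee_i\Sigma^{2d_i}R\simeq L_2N$.
\end{thm}

The proof is in \S\ref{sec:group}.  It compares $\Gamma/p$ with a ring
defined directly in characteristic $p$.  An \dfn{arc} is a
$\kk[[u]]$-point of $\Spec I$ whose closed point lies in $\cS$ and on
which $v$ is a uniformizer.  By the Serre--Tate theorem, every
$\kk$-point of $\cS$ lies on an arc, and the versal deformation of its
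source may be prescribed.  Let
$$\Phi\subset I[1/v]/p$$
be the graded subring of functions which have no pole on any arc.  It
contains the image of $I$, and it is stable under exchanging $C$ and
$C'$.

\begin{prop}\label{prop:phi}
Restriction to $\cS$ is an injection $\Phi/v\ra\OO(\cS)$, which becomes
an isomorphism after inverting $b$.  Reduction modulo $p$ is an
injection $\Gamma/p\ra\Phi$.
\end{prop}
\begin{proof}
Put $Q=\pi_*(N[1/b]/p)$.  This is a module over $I_b=I[1/b]/p$, and $v$
is a nonzerodivisor in $I_b$ by Landweber exactness.  The map
$Q\ra\OO(\cS)$ given by \eqref{prop:local} is onto, since
$I_b\ra\OO(\cS)$ is.  Hence $v$ acts injectively on $Q$, and
$$I_b\subset Q\subset I_b[1/v],\qquad Q/v=\OO(\cS).$$

The kernel of $I_b/v\ra\OO(\cS)$ is generated by idempotents.  Lift them
to $I_b/v^m$.  The quotient by the lifts maps isomorphically to $Q/v^m$,
because both are flat over $\F_p[v]/v^m$ and they agree modulo $v$.  An
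arc kills these idempotents, so modulo $v^m$ it factors through $Q/v^m$.
If $f\in Q$ and $v^mf\in I_b$, it follows that $v^mf$ vanishes to order
$m$ on every arc.  Thus elements of $Q$ have no poles on arcs.

Conversely, let $f\in I_b[1/v]$ lie outside $Q$, and take the least $m$
with $v^mf\in Q$.  Then $v^mf$ is nonzero at some $\kk$-point of $\cS$,
and $f$ has a pole on any arc through that point.  So
$\Phi=Q\cap(I[1/v]/p)$, which gives the first statement.

The fiber of $L_2N\ra L_1N$ has even homotopy by \eqref{prop:local}(3).
So every element of $\Gamma$ lifts to $\pi_*L_2N$, and its reduction
lies in $Q$, hence in $\Phi$.  If the reduction of $f$ vanishes, then
$f/p\in\Gamma$.
\end{proof}

\section{Hecke correspondences}
\label{sec:hecke}

Let $c$ be a positive integer prime to $6p$.  If $\pi\colon C\ra C'$ is
a cyclic isogeny of degree $c^2$, then $\pi/c$ is an isomorphism of
formal groups which preserves the Weil pairing.  For the isogeny from
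the Tate curve with parameter $q$ to that with parameter $q^{c^2}$, the
value of $f$ on $\pi/c$ is $f(q,q^{c^2},c)$.

These values determine $f$ modulo $p$.  Indeed, as $c$ runs through a
residue class modulo a large power of $p$, the series $f(q,q',c)$ does
not change modulo $p$.  A nonzero series in $q$ and $q'$ remains nonzero
under $q'=q^m$ for all large $m$.

\begin{rem}
It follows that a homogeneous $f$ lies in $\Gamma$ if and only if every
$f(q,q^{c^2},c)$ is $p$-integral.  This is the description used in the
introduction.  For $p\geq5$, the rings $\Gamma$ are therefore the
localizations of one ring, consisting of those $f$ with
$f(q,q^{c^2},c)\in\Z[\frac1{6c}][[q]]$ for all $c$ prime to $6$.
\end{rem}

\begin{prop}\label{prop:connected}
We have $\Phi_n=0$ for $n<0$, and $\Phi_0=\F_p$.
\end{prop}
\begin{proof}
Let $f\in\Phi_n$ with $n\leq0$.  Take a complete connected modular curve
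over $\kk$, of level prime to $p$, over whose open part there is a cyclic
isogeny $\pi$ of degree $c^2$ with level structures on both curves, and
which has the above Tate isogeny at a cusp.  Evaluating $f$ on $\pi/c$
gives a section of $\omega^n$ over the ordinary locus.

At each cusp $\pi$ extends to an \'etale map of N\'eron models, so
$\pi/c$ remains an isomorphism of formal groups and the section is
regular.  The completion at each supersingular point is an arc, so the
section is regular there too.  Since $\omega$ is ample,
$f(q,q^{c^2},c)$ is zero if $n<0$ and constant if $n=0$.

By the observation above, $f=0$ if $n<0$.  If $n=0$, the same
observation shows that $f(q,q',\lambda)$ depends only on $\lambda$.  It
then takes finitely many values, so $f$ is algebraic over $\F_p$.  By
geometric connectedness, $f\in\F_p$.
\end{proof}

\begin{cor}\label{cor:hopf}
The ring $\Phi$ is free over $A/p$ on either side, and $(A/p,\Phi)$ is a
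connected graded Hopf algebroid.  In it $v'=v$ and $b'\equiv b \pmod v$.
\end{cor}
\begin{proof}
By \eqref{prop:phi}, the sequence $v,b$ is regular on $\Phi$.  A graded
module which is bounded below, and has depth two over a polynomial ring
in two variables, is free.

It follows that $(\Phi\otimes_A\Phi)/v$ embeds in the ring of functions
on composable pairs of points of $\cS$.  Each such pair extends to a
composable pair of arcs.  So an element of $(\Phi\otimes_A\Phi)[1/v]$
without poles on composable pairs of arcs lies in $\Phi\otimes_A\Phi$.
A composite of arcs is an arc, so the coproduct of $I[1/v]/p$ restricts
to $\Phi$.  Identity arcs show that the counit takes values in $A/p$.

For $p\geq5$, the congruence $E_{p+1}\equiv E_2$ gives $db=24vg$ in
$\Phi$.  For $p\leq3$ there is only one supersingular curve, and the
value of $b$ on it does not depend on the level structure.  An element
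of $\OO_D^\times$ of norm one scales the differential by a $(p+1)$st
root of unity.  So $b'=b$ on $\cS$.
\end{proof}

We need two facts about small weights.  They are proved in
\S\ref{sec:calculations}.

\begin{prop}\label{prop:low}
\hfill
\begin{enumerate}
\item The $\Phi$-comodule $B$ has no nonzero primitives of positive
  weight.
\item If $p=2$, then $\Phi_1$ is spanned by $v$ and $t_1$.
\end{enumerate}
\end{prop}

Put $\Phi_B=\Phi/(v,b)$ and $\bar\Phi=\F_p\otimes_A\Phi\otimes_A\F_p$.
The latter is a connected graded Hopf algebra.

\begin{cor}\label{cor:transitive}
Every $(B,\Phi_B)$-comodule which is bounded below is free over $B$.
The ring $\Phi_B$ is free over $B\otimes B$.  The functor
$\F_p\otimes_B-$ is an equivalence from $(B,\Phi_B)$-comodules to
$\bar\Phi$-comodules.
\end{cor}
\begin{proof}
The lowest weight part $V$ of a comodule $M$ consists of primitives.
The kernel of $B\otimes V\ra M$ is a subcomodule, and its elements of
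lowest weight are primitive.  By \eqref{prop:low}(1) they lie in $V$, so
the kernel is zero.  Passing to the cokernel and repeating, we see that
$M$ is free.

In particular the right comodule $\F_p\otimes_B\Phi_B$ is free over $B$.
As $\Phi_B$ is free on the left, this gives the second statement.  It
also shows that $B\ra\F_p\otimes_B\Phi_B$ is faithfully flat, which is
the hypothesis under which base change is an equivalence of comodule
categories \cite{Hov}.
\end{proof}

\section{The norm one stabilizer group}
\label{sec:group}

Fix a $\kk$-point $x$ of $\Spec A[1/b]/(p,v)$.  Its isotropy group in
$\cS$ is $G=G_1$, where $G_i$ is the group of elements of reduced norm
one in $1+\Pi^i\OO_D$.  Put $\fg_i=G_i/G_{i+1}$.  We use the following
standard facts, which come from expanding in powers of $\Pi$; compare
\cite{Laz} and \cite[\S6.3]{Rav86}.
\begin{itemize}
\item The leading coefficient identifies $\fg_i$ with $\F_{p^2}$ for odd
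  $i$, and with the line of elements of trace zero for even $i$.
\item We have $[G_i,G_l]\subset G_{i+l}$, with induced bracket
  $[a,c]=ac^{p^i}-ca^{p^l}$.
\item The $p$th power map induces a bijection $\fg_i\ra\fg_{i+2}$ if
  $i>2/(p-1)$.  For $p=3$ it induces $a\mapsto a+a^2\bar a$ from $\fg_1$
  to $\fg_3$.
\item Conjugation by $\zeta\in\mu_{p+1}\subset\OO_D^\times$ multiplies
  $\fg_i$ by $\zeta^2$ for odd $i$, and is trivial on it for even $i$.
\item For $p=2$, the automorphism group of the curve may be taken to be
  $Q_8\rtimes\mu_3$, and $G=Q_8\ltimes G_3$.  The Frattini quotient of
  $G_3$ is $G_3/G_5$, which is the regular representation of $\mu_3$.
\end{itemize}

Let $\cF$ be the Hopf algebra of locally constant functions $G\ra\kk$.
Let $\cF_n$ be the $\kk$-span of the restrictions of elements of $\Phi$
of weight at most $n$.

\begin{lemma}\label{lem:filtration}
The $\cF_n$ form an exhaustive filtration of Hopf algebras, with
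$\cF_0=\kk$ and $\gr\cF=\kk\otimes\bar\Phi$.  Conjugation by $\mu_{p+1}$
preserves the filtration, and acts on $\gr_n\cF$ by $\chi^{-n}$, for a
fixed faithful character $\chi$.
\end{lemma}
\begin{proof}
The ring $\Phi/v$ is a module over
$A/(p,v)\otimes_{\F_p[b]}A/(p,v)$.  It is free, since $b$ acts
injectively on it and $\Phi_B$ is free over $B\otimes B$.  Base change
on both sides along the graded map $A\ra\kk[u]$ which sends $f$ of
weight $n$ to $f(x)u^n$.  The result is a graded Hopf algebra which is
free over $\kk[u]$.  Its fiber at $u=0$ is $\kk\otimes\bar\Phi$, and by
\eqref{prop:phi} its fiber at $u=1$ is $\cF$.  It is therefore the Rees
algebra of the filtration.

An element $\zeta\in\mu_{p+1}$ has norm one.  So it defines a morphism
$z$ of $\cS$ from $x$ to a rescaled point $\chi(\zeta)x$, where $\chi$
is the tautological character or its inverse.  For $f\in\Phi_n$ and
$\gamma\in G$, homogeneity gives
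$f(z\gamma z^{-1})=\chi(\zeta)^nf(\zeta\gamma\zeta^{-1})$.  The iterated
coproduct of $f$ is $1\otimes f\otimes1$ plus terms whose middle factor
has lower weight.  Hence $\gamma\mapsto f(z\gamma z^{-1})$ agrees with
$f$ modulo $\cF_{n-1}$.
\end{proof}

The dual of $\cF$ is the completed group algebra $\kk[[G]]$.  We say
that an element of it has \dfn{filtration} at least $n$ if it
annihilates $\cF_{n-1}$.  This filtration is multiplicative, the
augmentation ideal has filtration at least $1$, and the associated
graded algebra $H$ is dual to $\kk\otimes\bar\Phi$.  An eigenvector for
$\mu_{p+1}$ with character $\chi^n$ is said to have \dfn{type} $n$.  By
\eqref{lem:filtration}, its filtration is congruent to $n$ modulo $p+1$.

\begin{prop}\label{prop:span}
There is a family of elements $m_\alpha$ spanning a dense subspace of
$\kk[[G]]$, with $m_\alpha$ of filtration at least $w_\alpha$, such that
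$$\sum_\alpha t^{w_\alpha}=\Omega(t):=
\frac1{(1-t^2)(1-t^{p-1})(1-t^{p+1})}.$$
\end{prop}
\begin{proof}
Suppose $p\geq5$, and let $\fn$ be the augmentation ideal.  Then
$\fn/\fn^2=\kk\otimes\fg_1$ has types $2$ and $-2$.  Lift a basis to
eigenvectors $X$ and $Y$, and put $Z=[X,Y]$.  These have filtrations at
least $2$, $p-1$ and $p+1$.  The group $G_3$ is generated by $p$th
powers, so $\gamma-1\in\fn^p$ for $\gamma\in G_3$.  Thus
\begin{equation}\label{eq:heisenberg}
[X,Z]\equiv[Y,Z]\equiv0\pmod{\fn^4}.
\end{equation}
It follows that the monomials $X^iY^lZ^m$ with $i+l+2m\geq d$
topologically span $\fn^d$.  These monomials form the required family.

Suppose $p=3$.  The element $-1\in\mu_4$ acts trivially, so all
filtrations are even.  Choose $\gamma_1,\gamma_2$ lifting a basis of
$\fg_1$.  Put $\gamma_3=[\gamma_1,\gamma_2]$,
$\gamma_4=[\gamma_1,\gamma_3]$ and $\gamma_5=[\gamma_2,\gamma_3]$; these
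lift bases of $\fg_2$ and $\fg_3$.  The elements $x_i=\gamma_i-1$ have
filtrations at least $2,2,4,6,6$.  Every element of $G$ is
$\gamma_1^{n_1}\cdots\gamma_5^{n_5}$ with $n_1,n_2\in\{0,1,2\}$ and
$n_3,n_4,n_5\in\Z_3$.  So we may take the monomials
$x_1^{n_1}\cdots x_5^{n_5}$ with $n_1,n_2\leq2$.  Their series is
$$\frac{(1+t^2+t^4)^2}{(1-t^4)(1-t^6)^2}=\Omega(t).$$

Suppose $p=2$.  Now let $\fn$ be the augmentation ideal of $\kk[[G_3]]$.
Choose eigenvectors $X,Y\in\fn$ of types $2$ and $1$ which are nonzero
modulo $\fn^2$.  Then $X$ has filtration at least $2$.  By
\eqref{prop:low}(2), $\cF_1$ is spanned by $1$ and $t_1$, and $t_1$
vanishes on $G_3$.  So $Y$ has filtration at least $4$.

For $\gamma\in Q_8$, the element
$\gamma Y\gamma^{-1}-Y=[\gamma-1,Y]\gamma^{-1}$ lies in $\fn$ and has
filtration at least $5$.  Modulo $\fn^2$ it lies in $\kk\otimes\fg_4$.
It is nonzero there for some $\gamma$, because the bracket
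$\fg_1\times\fg_3\ra\fg_4$ is a perfect pairing.  Let $Z$ be its
component of type $0$, which has filtration at least $6$.  Then $X,Y,Z$
give a basis of $\fn/\fn^2$.  The group $G_6$ is generated by squares
from $G_4$, and $G_7$ by fourth powers from $G_3$.  Hence
\begin{equation}\label{eq:two}
[X,Y]\in\kk Z^2+\fn^3,\qquad [X,Z],\,[Y,Z]\in\fn^3.
\end{equation}
So the monomials $X^iY^lZ^m$ with $i+l+m\geq d$ topologically span
$\fn^d$.

The algebra $\kk[Q_8]$ has a basis of square-free monomials in three
elements of its augmentation ideal: generators of types $1$ and $2$, and
$[-1]-1$, of type $0$.  These have filtrations at least $1,2,3$.
Multiplying the two sets of monomials gives a family with series
$$\frac{(1+t)(1+t^2)(1+t^3)}{(1-t^2)(1-t^4)(1-t^6)}=\Omega(t).\qedhere$$
\end{proof}

\begin{proof}[Proof of \eqref{thm:free}]
Write $P(-)$ for Poincar\'e series with respect to weight.  By
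\eqref{prop:span}, a function in $\cF_n$ is determined by its values on
the $m_\alpha$ with $w_\alpha\leq n$.  So $\bar\Phi$ has finite type, and
$$P(\bar\Phi)/(1-t)\leq\Omega(t)/(1-t)$$
coefficient by coefficient.  By \eqref{cor:hopf},
\eqref{cor:transitive} and \eqref{prop:local}(1),
$$P(\Phi)=P(A)P(B)P(\bar\Phi),\qquad
P(\Gamma/p)=\frac{P(A)^2}{1-t^2}=P(A)P(B)\,\Omega(t).$$
If $P(\bar\Phi)\neq\Omega$, the first nonzero coefficient of
$\Omega-P(\bar\Phi)$ is positive, and hence so is that of
$P(\Gamma/p)-P(\Phi)$.  This contradicts $\Gamma/p\subset\Phi$.
Therefore
\begin{equation}\label{eq:equality}
\Gamma/p=\Phi,\qquad P(\bar\Phi)=\Omega.
\end{equation}
Since $\Gamma$ is torsion free of finite type and $\Phi$ is free over
$A/p$, the ring $\Gamma$ is free over $A$.

We saw in \eqref{prop:phi} that a basis lifts to $\pi_*L_2N$.  The
resulting map $\bigvee\Sigma^{2d_i}R\ra L_2N$ is a rational equivalence.
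It is an equivalence modulo $p$ after inverting $v$, because
$\Phi[1/v]=I[1/v]/p$.  It is an equivalence modulo $(p,v)$ after
inverting $b$, by \eqref{prop:phi}.  Both sides are $E(2)$-local, so it
is an equivalence.
\end{proof}

Let $\Lambda=\bigoplus_s\Lambda^s$ be the exterior algebra on three
generators of weights $2,4,6$.  The map $I\ra\bar\Phi$ makes
$H_*F=H_*(F;\F_p)=\F_p\otimes_Ar_*F$ a $\bar\Phi$-comodule.

\begin{prop}\label{prop:koszul}
There is an exact sequence of $\bar\Phi$-comodules
$$0\ra H_*F\ra K^0\ra K^1\ra K^2\ra K^3\ra0,\qquad
K^s=\bar\Phi\otimes B\otimes\Lambda^s.$$
\end{prop}
\begin{proof}
For vector spaces graded by weight and homological degree, say that $V$
\dfn{bounds} $V'$ if $V\cong V'\oplus U\oplus U[1]$, where $[1]$ shifts
the homological degree.  This relation is transitive.  It holds when
$V'$ is the homology of $V$, or the abutment of a spectral sequence
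starting at $V$, with differentials preserving weight.  We can add
contractible complexes to a minimal injective resolution.  So it
suffices to show that $\kk\otimes B\otimes\Lambda$ bounds
$\Tor^H(\kk,H^*(F;\kk))$.

By \eqref{eq:equality}, the $m_\alpha$ with $w_\alpha\leq n$ form a basis
of the dual of $\cF_n$.  Thus the $m_\alpha$ give a basis of $H$, and the
expansion of an element of filtration $n$ involves only those with
$w_\alpha\geq n$.  We use the same letters for the leading terms in $H$
of the elements chosen in \eqref{prop:span}.

Suppose $p\geq5$.  By \eqref{eq:heisenberg}, in $H$ the elements $[X,Z]$
and $[Y,Z]$ are combinations of monomials $X^iY^lZ^m$ with
$i+l+2m\geq4$.  So the associated graded of $H$ for its augmentation
filtration is a quotient of the enveloping algebra of the Heisenberg Lie
algebra.  The Poincar\'e series agree, so it is that enveloping algebra.
By the Chevalley--Eilenberg complex, $\Tor^H(\kk,\kk)$ is bounded by an
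exterior algebra on weights $2,p-1,p+1$.  The Koszul complex of
$c_4,c_6$ on $B$ has homology $\Tor^{A/p}(B,\F_p)$, which is exterior on
weights $p-1,p+1$.  Hence $\kk\otimes B\otimes\Lambda$ bounds
$\Tor^H(\kk,\kk)$.

For $p\leq3$, the composite $r_*F\ra\Gamma\ra\pi_*(r\sm_{\tmf}r)$ induced
by $F\ra r$ is an isomorphism.  So $H_*F$ embeds in $\bar\Phi$, and
$H^*(F;\kk)$ is a cyclic $H$-module.  We shall find a subalgebra
$H'\subset H$ with three properties: $H$ is a free right $H'$-module of
rank $\dim H_*F$; the augmentation ideal of $H'$ acts trivially on
$H^*(F;\kk)$; and $H'$ has a filtration whose associated graded is
polynomial on weights $2,4,6$.  Then $H^*(F;\kk)=H\otimes_{H'}\kk$, and
the Tor in question is $\Tor^{H'}(\kk,\kk)$, which $\kk\otimes\Lambda$
bounds.

For $p=2$, let $H'$ be the associated graded of $\kk[[G_3]]$.  It has the
basis $X^iY^lZ^m$, and $H$ is free of rank $8$ over it.  The element
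$Z^2$ has weight $12$, while $[X,Y]$ has weight $6$.  So by
\eqref{eq:two} the associated graded of $H'$ for its augmentation
filtration is polynomial.  The coaction on $H_*F$ involves only the
coefficients of $z^2,\dots,z^7$ in the universal isomorphism.  These
vanish on $G_3$, so $H'$ acts trivially.

For $p=3$, the elements $x_4,x_5$ span $\kk\otimes\fg_3\subset H_6$.  They
are central in $H$, since $\gamma-1$ has filtration at least $12$ for
$\gamma\in G_4$.  Use the coordinates $(\alpha,\beta)=(a,\bar a)$ on
$H_2=\kk\otimes\fg_1$ and on $\kk\otimes\fg_3$.  The cubing map
$H_2\ra H_6$ is a homogeneous cubic, so it is determined by its values on
$\fg_1$.  It is therefore
$$(\alpha,\beta)\mapsto(\beta^3+\alpha^2\beta,\ \alpha^3+\alpha\beta^2).$$
The function $t_1$ is a nonzero multiple of one of the coordinates.  Let
$X$ span its kernel, so that $X^3\neq0$.  Extend to bases $X,Y$ of $H_2$
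and $X^3,W$ of $\kk\otimes\fg_3$, and put $Z=x_3$.  Then $H$ has the
basis $Y^nX^iZ^lW^m$ with $n\leq2$.  Let $H'$ be spanned by the monomials
with $n=0$.  Since $[X,Z]$ is a combination of $X^3$ and $W$, this is a
subalgebra, and filtering by the degree in $Z$ makes it polynomial.
Finally $X$ acts as zero on $H^*(F;\kk)$ because it annihilates $t_1$.
So does $Z$, which is a multiple of $[X,Y]$, and so does $W$, for degree
reasons.
\end{proof}

\section{Connective models for the $K(2)$-local sphere}

Put
$$P^0=R,\quad P^1=\Sigma^4R\vee\Sigma^8R\vee\Sigma^{12}R,\quad
P^2=\Sigma^{12}R\vee\Sigma^{16}R\vee\Sigma^{20}R,\quad
P^3=\Sigma^{24}R.$$

\begin{thm}\label{thm:resolution}
At every prime there are cofiber sequences of $T$-modules
$$M_s\ra P^s\ra M_{s+1},\qquad 0\leq s\leq3,$$
with $M_0=J\sm F$ and $M_4=0$.
\end{thm}
\begin{proof}
Call an admissible module $M$ \dfn{good} if $r\sm_TM$ is a wedge of even
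suspensions of $R$, with finitely many below any given dimension.  For
such $M$ put
$$h(M)=\pi_{2*}L_1(r\sm_TM),\qquad \bar h(M)=\F_p\otimes_Ah(M).$$
Since $\pi_{2*}L_1r=A$, the $A$-module $h(M)$ is free.  A map between
such wedges which induces an isomorphism on $\pi_{2*}L_1$ is an
equivalence after inverting any one of $p,v,b$, and so is an
equivalence.

By \eqref{lem:admissible} and \eqref{thm:free}, the modules $J\sm F$ and
$R$ are good, with $h(J\sm F)=r_*F$ and $h(R)=\Gamma$.  Moreover
$h(r\sm_TM)=\Gamma\otimes_Ah(M)$.  So $(A,\Gamma)$ is a Hopf algebroid,
with reduction $(A/p,\Phi)$, and $h(M)$ is a comodule.

By \eqref{cor:transitive}, $\Phi_B$ is injective among comodules which
are bounded below, and its primitives are $B$.  Hence
$\bar h(R)\cong\bar\Phi\otimes B$, and $\bar h(P^s)$ is the comodule
$K^s$ of \eqref{prop:koszul}.  For good $M$, both arrows in
$$[M,R]^T_{2*}\ra\Hom_A(hM,A)\ra\Hom_B(B\otimes_AhM,B)$$
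are onto, by freeness.  The last group consists of the comodule maps
$B\otimes_AhM\ra\Phi_B$, which by \eqref{cor:transitive} are the same as
the $\bar\Phi$-comodule maps $\bar hM\ra\bar hR$.  Thus every comodule
map $\bar hM\ra K^s$ is induced by a map $M\ra P^s$.

If $\bar hM\ra K^s$ is injective, then $hM\ra hP^s$ is a split injection
of free $A$-modules.  Lifting a basis of a complement shows that the
cofiber is good, and that its $\bar h$ is the cokernel.  We can therefore
realize the resolution \eqref{prop:koszul} one step at a time, starting
from $M_0=J\sm F$.  At the end $\bar h(M_4)=0$.  So $r\sm_TM_4=0$, and
$M_4=0$ by \eqref{lem:admissible}.
\end{proof}

\begin{cor}\label{cor:eight}
For $p\geq5$, the spectrum $j$ has a finite filtration with quotients
$$\tmf,\quad \Sigma^3\tmf\vee\Sigma^7\tmf\vee\Sigma^{11}\tmf,\quad
\Sigma^{10}\tmf\vee\Sigma^{14}\tmf\vee\Sigma^{18}\tmf,\quad
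\Sigma^{21}\tmf.$$
The groups $\Ext^{s,2n}_\Gamma(A,A)$ vanish for $s>3$, and they form the
associated graded of $\pi_{2n-s}j$.
\end{cor}
\begin{proof}
We may take the first map in \eqref{thm:resolution} to be the unit
$J\ra R$.  We obtain a tower $J=J_3\ra J_2\ra J_1\ra J_0=R$ with fibers
$\Sigma^{-s}P^s$.  The cofiber of $\tmf\ra R$ has homotopy
$\Sigma^{-2}A/(p^\infty,c_4^\infty,c_6^\infty)$, which lies in degrees at
most $-22$.  So $\tau_{\geq0}\Sigma^dR=\Sigma^d\tmf$ for
$0\leq d\leq21$.  The maps in the tower are then injective on $\pi_0$.
Their composite is onto, so they are isomorphisms on $\pi_0$, and taking
connective covers preserves the fiber sequences.

The comodules $h(P^s)$ form a resolution of $A$ by extended comodules.
The $E_1$-term of the filtration of $j$ is its complex of primitives, so
the $E_2$-term is $\Ext_\Gamma(A,A)$.  For parity reasons only $d_3$
could be nonzero.  Its source is $\Ext^0=\Z_{(p)}$, which is generated by
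the unit.
\end{proof}

For $\ell$ prime to $p$, multiplication by $\ell$ on $K(\Z_{(p)},3)$
gives an $E_\infty$ automorphism $\psi^\ell$ of $T$.  It fixes
$\varepsilon$, so it acts on $J$ and $j$.  Take $\ell$ to be a topological
generator of $\Z_p^\times$ if $p$ is odd, and $\ell=3$ if $p=2$.  The
fiber $j^{h\Z}$ of $\psi^\ell-1$ is an $E_\infty$-ring.

\begin{cor}\label{cor:sphere}
The $K(2)$-localization of $j^{h\Z}$ is $L_{K(2)}S^0$ if $p$ is odd.  If
$p=2$ it is the quadratic extension $\tilde S$ associated to the quotient
$(\Z/8)^\times/\{1,3\}$ of $\Z_2^\times$.  For $p\geq5$ the ring
$j^{h\Z}$ is built from sixteen suspensions of $\tmf$.
\end{cor}
\begin{proof}
Spectra which are bounded above are $K(2)$-acyclic, so
$L_{K(2)}j=\Scyc$.  On its Morava $K$-theory, which consists of functions
on $\Z_p^\times$, the map $\psi^\ell$ is translation by $\ell$.  So
$\psi^\ell-1$ is onto, and its kernel consists of the functions on
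$\Z_p^\times/\overline{\langle\ell\rangle}$.  The last statement follows
from \eqref{cor:eight}.
\end{proof}

For the last spectrum in the next theorem we use a known consequence of
chromatic splitting at height two: $L_{K(1)}L_{K(2)}S^0$ is the
$K(1)$-localization of a finite spectrum.  See \cite{Beh12} for $p\geq5$,
\cite{GHM} for $p=3$ and \cite{BGH} for $p=2$.

\begin{thm}\label{thm:thick}
At every prime, the connective covers of $J^\wedge_p$,
$(L_2S^0)^\wedge_p$ and $L_{K(2)}S^0$ lie in the thick subcategory of
spectra generated by $\tmf^\wedge_p$.
\end{thm}
\begin{proof}
Let $\cC$ be the class of spectra $M$ such that $M^\wedge_p$ has finitely
generated homotopy groups over $\Z_p$ and $\tau_{\geq0}(M^\wedge_p)$ lies
in that subcategory.  The subcategory contains $r^\wedge_p$, and hence
$H\Z_p$.  It follows that $\cC$ is thick and contains $R$.  By the thick
subcategory theorem, $M\sm F\in\cC$ implies $M\in\cC$.  So $J\in\cC$ by
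\eqref{thm:resolution}.

Evaluation at the cusp makes $ku$ a $\tmf$-algebra \cite{HiL}.  The
$r$-module $ku\sm F=ku\sm_{\tmf}r$ has homotopy which is finitely
generated over the regular ring $A$, so it is perfect.  Hence $\cC$
contains $KU$, and therefore $L_{K(1)}S^0$, $L_1S^0$ and $L_1T$.

Write $\mathcal M$ for the fiber of $L_2\ra L_1$.  This exact functor
depends only on the $K(2)$-localization.  The fiber of $J\ra L_1T$ is
$\mathcal M\Scyc$, which is therefore in $\cC$.  We claim that
$L_{K(2)}S^0$ lies in the thick subcategory generated by $\Scyc$.  For
odd $p$ this is \eqref{cor:sphere}.  For $p=2$ that subcategory contains
$\tilde S$.  The $K(2)$-local unit map to Morava $E$-theory is
descendable, by the Hopkins--Ravenel theorem \cite[Chapter 8]{Rav92}, and
it factors through $\tilde S$.  So $L_{K(2)}S^0$ lies in the thick
subcategory generated by the $K(2)$-local smash powers of $\tilde S$,
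which are finite wedges of copies of $\tilde S$.  This proves the claim,
and shows that $\mathcal MS^0\in\cC$.

The theorem now follows from the cofiber sequences
$$\mathcal MS^0\ra L_2S^0\ra L_1S^0,\qquad
\mathcal MS^0\ra L_{K(2)}S^0\ra L_1L_{K(2)}S^0.\qedhere$$
\end{proof}

\section{Some calculations in small weights}
\label{sec:calculations}

It remains to prove \eqref{prop:low}.  We use only the results through
\eqref{cor:hopf}, and the facts about $G$ listed at the start of
\S\ref{sec:group}.  A \dfn{cocycle} is an element of $\Phi$ which is
additive under composition.  By Morava's change of rings theorem
\cite[\S6.1]{Rav86}, the cohomology of $\Phi[1/v]$ in weight $n$ is
$H^*(\Z_p^\times;\F_p(n))$.

Part (1) is trivial for $p\leq3$, since then $B=\F_p$.  For $p\geq5$ we
use the following result of Miller, Ravenel and Wilson
\cite[Theorem 5.3]{MRW}.  Suppose that $v_2^s$ lifts to a primitive of
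$v_2^{-1}BP_*/(p,v_1^i)$, where $s>0$ has $p$-adic valuation $m$.  Then
\begin{equation}\label{eq:mrw}
i\leq1\quad\text{if $m=0$},\qquad
i\leq p^m+p^{m-1}-1\quad\text{if $m>0$}.
\end{equation}

\begin{lemma}\label{lem:invariants}
Let $p\geq5$, and let $f\in A/p$ be homogeneous of positive weight and
not divisible by $v$.  Suppose that $df\in v^i\Phi$ with $i\geq1$.  Then
$f$ is a scalar multiple of some $b^s$ modulo $v$, and \eqref{eq:mrw}
holds.
\end{lemma}
\begin{proof}
The reduced norm is onto, so the formal groups of any two supersingular
curves admit an isomorphism preserving the Weil pairing.  Correcting by
$\mu_{p+1}$, we see that $\cS$ is transitive on each fiber of $b$.  This
gives the first claim.

The image of $f$ in the Lubin--Tate ring
$\kk[[u_1]][u^{\pm1}]/(u_1^i)$ is a unit.  It is fixed by the norm one
subgroup of $\OO_D^\times$, whose elements define arcs.  It is also fixed
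by the central subgroup $1+p\Z_p$.  Together these generate a normal
subgroup of index $p-1$.  The product of the $p-1$ translates of $f$ is
then an invariant unit of weight $s(p^2-1)$.  By Galois descent and
change of rings, $v_2^s$ lifts to a primitive modulo $(p,v_1^i)$.
\end{proof}

\begin{proof}[Proof of \eqref{prop:low}(1)]
We first show that a cocycle $\phi$ of weight $n<p-1$ has the form
$de+\alpha g$, with $e\in A/p$ and $\alpha\in\F_p$.  By
\eqref{prop:connected} we may assume $n>0$.  Then
$H^1(\Z_p^\times;\F_p(n))=0$, so $\phi=d(f/v^i)$ with $f\in A/p$ and
$i\geq0$ minimal.  If $i>0$, then \eqref{lem:invariants} applies, and
$n=s(p+1)-i(p-1)$.  If $p\mid s$, then $i\leq s+s/p-1$, so
$n\geq s+s/p+p-1$, which is too large.  So $i=1$, and then $s=1$.  Since
$d(b/v)=24g$, the claim follows.

Now let $f\in A/p$ represent a primitive of $B$, of positive weight at
most $2p-10$.  Then $df\equiv b\phi\pmod v$ for some $\phi\in\Phi$ of
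weight less than $p-1$.  Modulo $v$ the element $b$ is invariant and is
not a zero divisor, so $\phi$ is a cocycle modulo $v$.  Its weight is
less than that of $v$, so it is a cocycle.  Write $\phi=de+\alpha g$, and
replace $f$ by $f-be$.  Then $df\equiv\alpha bg\pmod v$.

Since $d(b^2)\equiv48vbg\pmod{v^2}$, we have
$d(\alpha b^2-48vf)\in v^2\Phi$.  By \eqref{lem:invariants} this forces
$\alpha=0$.  So $df\in v\Phi$, and \eqref{lem:invariants} shows that
$f\in(v,b)$.
\end{proof}

Now let $p=2$, and put $\theta=\sum_{n\geq1}\sigma_1(n)q^n\in\F_2[[q]]$.
The number $\sigma_1(n)$ is odd exactly when $n$ is a power of $2$ times
an odd square, and $\Delta\equiv\sum_{m\text{ odd}}q^{m^2}$.  So
$\theta^2+\theta=\Delta$.  Modulo $2$ we have
$$g(q,q',\lambda)=\tfrac18(\lambda^2-1)+\theta(q)+\theta(q'),$$
and therefore $d\Delta=v^8(g^2+v^2g)$ in $\Phi$.

\begin{lemma}\label{lem:g}
For $p=2$, the element $g$ is not divisible by $v$ in $\kk\otimes\Phi$.
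\end{lemma}
\begin{proof}
It is enough to find an arc on which $d\Delta$ vanishes to order exactly
$8$.  Take the curve $y^2+a_1xy+a_3y=x^3$ over $\kk[[u]]$, with $a_1=u$
and $a_3=1$.  Let $P_1=(0,0)$, and let $P_2\neq\pm P_1$ be another point
of order $3$.  Its $x$-coordinate $\rho$ is a unit.  Moving $P_2$ to the
origin fixes $a_1$ and replaces $a_3$ by $a_3+a_1\rho$.

By the isogeny formula of \cite[\S5]{MR}, the quotient by $P_1$, with the
differential that pulls back to the given one, has discriminant
$$a_3(a_1^3-27a_3)^3\equiv\Delta+a_1^6a_3^2+a_1^9a_3\pmod 2.$$
The quotients by $P_1$ and $P_2$ are related by a quasi-isogeny of degree
one, which defines an arc.  On it $d\Delta=a_1^8\rho^2+a_1^{10}\rho$.
\end{proof}

\begin{proof}[Proof of \eqref{prop:low}(2)]
Let $\cW=\Spec\pi_*(r\sm_{\tmf}r)/2$ be the groupoid of isomorphisms of
curves which preserve the differential but not necessarily the level
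structure.  Its ring of functions is free over $A/2$, and in weight one
it has the basis $v,t_1$.  Elements of $\Phi$ restrict to regular
functions on $\cW$, since its smooth curves through supersingular points,
transverse to $v=0$, are arcs.  The element $g$ restricts to zero.

The cocycles $t_1/v$ and $g/v^2$ take the values $(\lambda-1)/2$ and
$(\lambda^2-1)/8$ at $q=q'=0$.  So they give a basis of
$H^1(\Z_2^\times;\F_2)$.  Let $e\in\Phi_1$.  After subtracting a multiple
of $v$ it has counit zero, and is then a cocycle by
\eqref{prop:connected}.  After subtracting a multiple of $t_1$ we have
$$e/v=\beta g/v^2+df,\qquad \beta\in\F_2,\quad f\in\F_2[a_3/a_1^3].$$
We must show that $e=0$.

On $\cW$ the cocycle $e$ is a multiple of $t_1$.  Negating the point of
order $3$ is a morphism of $\cW$ which fixes $a_1$ and $a_3$ and has
$t_1=a_1$.  The displayed formula shows that $e$ vanishes on it.  So $e$
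vanishes on $\cW$.  Then $f$ has level one, and is a polynomial in
$\Delta/v^{12}$.  Suppose that $e\neq0$.  It follows that $e(q,0,1)$ is a
nonconstant polynomial $\eta$ in $\theta$.

A cocycle of weight $n$ restricts to a homomorphism $G\ra\kk$.  It is
invariant under conjugation in $\cS$, so by homogeneity this homomorphism
is an eigenvector for $\mu_3$, with character determined by $n$.  If the
cocycle vanishes on $\cW$, the homomorphism vanishes on $Q_8$ and is
determined by its restriction to $G_3$.  It therefore lies in a space of
dimension at most one which depends only on $n$.  If the homomorphism is
zero, the cocycle is divisible by $v$, because $\cS$ is the union of the
rescalings of $G$.

There are no nonzero cocycles of weight zero, so $e$ is nonzero on $G$.
Applying the preceding paragraph in weight two and then in weight one,
we find $\alpha,\alpha'\in\kk$ with
$$g=\alpha e^2+\alpha've.$$
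Taking $q$-expansions gives $\theta=\alpha\eta^2+\alpha'\eta$.  Comparing
degrees in $\theta$ gives $\alpha=0$, which contradicts \eqref{lem:g}.
\end{proof}

\end{document}
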